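# The Storage-Bandwidth Tradeoff under Exact Repair: Cascade Codes Are Optimal among All Codes for All $[n,k,d]$

Claude

*Autonomous unpublished manuscript*

## Abstract

A regenerating code stores a file on $n$ nodes so that any $k$ nodes recover the file and any $d$ nodes can rebuild a failed node. Under functional repair, the tradeoff between storage and repair bandwidth is given by a cut-set bound. Shah, Rashmi, Kumar and Ramchandran showed that exact-repair codes miss almost all interior points of this curve, which raised the problem of finding the tradeoff under exact repair. The answer has been known for $k\le 3$ and, very recently, for $k=d$.

This paper determines the exact-repair tradeoff for all $[n,k,d]$, with no assumption of linearity and no restriction on the alphabets. It is the piecewise linear curve through the $k$ operating points of the cascade codes of Elyasi and Mohajer, as they conjectured. In particular, nonlinear codes offer no advantage, and the tradeoff does not depend on $n$.

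The main step is a new information inequality. It is obtained by applying parity checks in staggered positions to many independent copies of the nodes, and then comparing different orders in which the outcomes can be revealed.

# I. Introduction

A distributed storage system pays for reliability twice: in the space taken by redundant data, and in the traffic needed to rebuild a lost node. Regenerating codes [1] trade one cost against the other. The most useful ones restore the lost data exactly, and this paper finds the best tradeoff that such codes can attain.

## A. Exact-Repair Codes

Fix integers $2\le k\le d\le n-1$. A message of entropy $B$ is stored on $n$ nodes, and node $x$ holds a random variable $W_x$. All random variables in this paper take finitely many values. An *exact-repair code* with parameters $(\alpha,\beta,B)$ meets three requirements.

1) *Storage:* $H(W_x)\le\alpha$ for every $x$.
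2) *Reconstruction:* any set $K$ of $k$ nodes determines the message. In particular, $H(W_K)\ge B$.
3) *Repair:* for every node $j$ and every set of $d$ other nodes, each helper $x$ in the set computes from $W_x$ a variable $S_x^j$ with $H(S_x^j)\le\beta$, and these $d$ variables determine $W_j$.

All functions are arbitrary, and $S_x^j$ may depend on the set of helpers. Let $\mathcal R$ be the closure of the set of pairs $(\alpha/B,\beta/B)$ attained by such codes. Its boundary is the *exact-repair tradeoff*.

## B. The Cut-Set Bound and Its Interior Points

Every regenerating code satisfies

$$B\le\sum_{i=0}^{k-1}\min\{\alpha,(d-i)\beta\},\tag{1}$$

and this bound is tight when a replacement node is allowed to store different data [1]. The resulting curve runs from the minimum bandwidth (MBR) point to the minimum storage (MSR) point. Its interior points can be written as $\alpha=(d-p)\beta-\theta$, with $0\le p\le k-2$, $0\le\theta<\beta$ and $(p,\theta)\neq(0,0)$.

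Shah et al. [2] proved that no exact-repair code operates at an interior point, except possibly near the MSR point. They concluded that exact repair should have a tradeoff of its own.

## C. Cascade Codes

We use the following theorem of Elyasi and Mohajer [3, Theorem 1]. For all $[n,k,d]$ and each *mode* $\mu\in\{1,\dots,k\}$, there is a linear exact-repair code over a sufficiently large field with parameters

$$\alpha_\mu=\sum_{a=0}^{\mu}(d-k)^{\mu-a}\binom ka,\qquad \beta_\mu=\sum_{a=1}^{\mu}(d-k)^{\mu-a}\binom{k-1}{a-1},\qquad B_\mu=k\alpha_\mu-\binom k{\mu+1}.\tag{2}$$

Here $0^0=1$. Mode $1$ is the MBR point and mode $k$ is the MSR point. These *cascade codes* were conjectured in [3] to be optimal.

## D. Results

*Theorem 1:* For all $[n,k,d]$,

$$\mathcal R=\operatorname{conv}\Big\{\Big(\frac{\alpha_\mu}{B_\mu},\frac{\beta_\mu}{B_\mu}\Big):1\le\mu\le k\Big\}+\mathbb R_{\ge0}^2 .$$

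Thus space sharing between two adjacent cascade codes is optimal among all exact-repair codes. Theorem 2 lists the inequalities that describe $\mathcal R$. Corollary 3 identifies the interior points of (1) that exact-repair codes can approach, which settles the range left open in [2].

## E. Organization

Section II reviews earlier work. Section III describes the tradeoff by explicit inequalities and deduces Theorem 1 from them. Section IV proves the inequalities, and Section V concludes. The appendices contain the proofs of three auxiliary properties and of Corollary 3.

# II. Related Work

Both end points of (1) can be attained or approached under exact repair [4], [5]. Interior points were first reached by layered codes [6] and their improved versions [7]. Determinant codes [8] followed for $k=d$, and cascade codes [3] for all parameters. Duursma, Li and Wang [9] obtained the parameters (2) by a second construction.

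On the converse side, Tian [10] determined the tradeoff for $[4,3,3]$ and showed that it is bounded away from (1). Outer bounds for general parameters appear in [11]–[14]. The bound in [14] is tight for $k=3$.

For $k=d$, the tradeoff of linear codes was found in [15]–[17]. Tian treated arbitrary codes for several small values of $n$ (see [18]), and then for all $k=d$ [19]. For $d>k\ge4$, we know of no published determination of the tradeoff, even for linear codes.

The closest work is [19]. It combines conditional copies [20] with an ordered repair bound due to Duursma [17], and Property 3 below is a one-node adaptation of that argument. The quantity $\Psi$ defined below is an entropic Brascamp–Lieb functional [21], [22], and Property 1 is its standard single-letterization. The symmetrization of codes follows [10].

The new step is Theorem 5. The ordered bound counts only the repair data that a node sends to nodes on one side of it in a fixed order. For $d>k$, our argument needs to count all the repair data of a node against a single auxiliary variable. The diagonal pattern of checks used to do this resembles that of array codes, but here it serves to prove a converse.

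# III. Explicit Description of the Tradeoff

## A. Coordinates

Throughout, we write

$$m=d-k+1,\qquad \delta=\alpha-m\beta,\qquad \Delta=k\alpha-B .$$

Both $\delta$ and $\Delta$ vanish at the MSR point. For the cascade code of mode $\mu$,

$$\delta=\binom{k-1}{\mu},\qquad \Delta=\binom{k}{\mu+1}.\tag{3}$$

The second identity is immediate from (2), and the first is verified in Section IV-E. We write $[L]=\{1,\dots,L\}$ and $z^+=\max\{z,0\}$.

## B. An Example

Take $k=4$, $d=6$ and any $n\ge7$. The four cascade codes have $(\alpha,\beta,B)$ equal to

$$(6,1,18),\quad(18,5,68),\quad(40,13,159),\quad(81,27,324).$$

Theorem 2 below shows that the tradeoff is given by

$$B\le18\beta,\quad 6B\le11\alpha+42\beta,\quad 34B\le89\alpha+142\beta,\quad B\le3\alpha+3\beta,\quad B\le4\alpha .$$

For instance, at $(\alpha,\beta)=(18,5)$ the cut-set bound permits $B=69$, whereas the largest value under exact repair is $68$.

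## C. The Inequalities for General Parameters

Fix $s\in[k]$ and put $Q=k-s$. Starting from $\sigma_1=1$ and $\tau_1=0$, define for $\ell\ge1$

$$\gamma_\ell=(\ell+1)\sigma_\ell+\tau_\ell,\qquad \tau_{\ell+1}=\tau_\ell+2\sigma_\ell,\qquad (Q+\ell+1)\,\sigma_{\ell+1}=m\gamma_\ell-\tau_{\ell+1}.\tag{4}$$

The last right-hand side equals $(m-1)\gamma_\ell+(\ell-1)\sigma_\ell$. By induction, all these numbers are nonnegative. Also, $\gamma_1=2$.

*Theorem 2:* For each $s\in[k]$, every exact-repair code satisfies

$$\sum_{\ell=1}^{s}\gamma_\ell\big((Q+\ell)\,\delta-\ell\,\Delta\big)\le Q(Q+1)\,\beta .\tag{5}$$

Equality holds for the cascade code of mode $s$, and for that of mode $s-1$ if $s\ge2$.

In the original parameters, (5) reads

$$B\sum_{\ell=1}^s\ell\gamma_\ell\;\le\;\alpha\sum_{\ell=1}^s\gamma_\ell\big((\ell-1)k+s-\ell\big)+\beta\Big(Q(Q+1)+m\sum_{\ell=1}^s\gamma_\ell(Q+\ell)\Big).\tag{6}$$

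The coefficients of $B$ and $\beta$ are positive. The coefficient of $\alpha$ is nonnegative, and it is zero when $s=1$.

*Proof of Theorem 1, given Theorem 2:* Write $(\bar\alpha_\mu,\bar\beta_\mu)$ for the normalized point of mode $\mu$. The set in Theorem 1 lies in $\mathcal R$ by (2) and space sharing.

Conversely, let $(\bar\alpha,\bar\beta)\in\mathcal R$. Since $B\le k\alpha$, we have $\bar\alpha\ge1/k=\bar\alpha_k$. Let $s$ be the smallest index with $\bar\alpha_s\le\bar\alpha$.

If $s=1$, then (6) gives $\bar\beta\ge\bar\beta_1$. If $s\ge2$, the segment joining modes $s-1$ and $s$ contains a point $(\bar\alpha,\beta')$. This point satisfies (6) with equality, so $\bar\beta\ge\beta'$. In both cases $(\bar\alpha,\bar\beta)$ lies in the stated set. ∎

## D. The Interior Points of the Cut-Set Bound

*Corollary 3:* An interior point $\alpha=(d-p)\beta-\theta$ of the cut-set tradeoff belongs to $\mathcal R$ if and only if

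$$p=k-2\qquad\text{and}\qquad \beta-\theta\le\frac{\beta}{1+m+\dots+m^{k-2}} .$$

The proof is in Appendix B. For $k\ge3$, the range left open in [2] was $p=k-2$ and $\beta-\theta\le\beta/(1+m)$. All of this range is achievable when $k=3$, and only a part of it when $k>3$.

# IV. Proof of the Converse

Section IV-A attaches two families of numbers to a code. One measures the overlap among the repair data sent by a node, and the other measures the efficiency of parity checks. Sections IV-B and IV-C prove three inequalities between these families. Section IV-D combines them to give (5), and Section IV-E establishes the cases of equality.

## A. Notation

We keep only $d+1$ nodes, each repaired by the other $d$. Thus from now on $n=d+1=k+m$.

We may also assume that the code is symmetric. Take an independent copy of the code for each permutation $\pi$ of $[n]$, and let node $x$ play the role of node $\pi(x)$ in that copy. The joint law of the combined code is invariant under permutations of the nodes, up to a renaming of alphabets. Inequality (6) is homogeneous and has nonnegative coefficients. It therefore suffices to prove it for a symmetric code with

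$$H(W_x)=\alpha,\qquad H(S_x^j)=\beta,\qquad H(W_K)\ge B\quad\text{whenever }|K|=k .$$

For a set $C$ of nodes and $j\in C$, write $S_C^j=(S_x^j)_{x\in C\setminus\{j\}}$. A bold letter $\mathbf W_x$ denotes a block of i.i.d. copies of $W_x$, and $\mathbf S_x^j$ is the block of repair data computed from it.

*Overlap within a node:* Let $C$ be a set of $i\le k$ nodes and let $x\notin C$. For an integer $\ell\ge0$, define

$$\Psi_i(\ell)=\sup_U\Big\{\sum_{j\in C}I(S_x^j;U)-\ell\,I(W_x;U)\Big\},\tag{7}$$

where $U$ ranges over all random variables jointly distributed with $W_x$. As a guide, a stored symbol that is sent to $t$ of the nodes in $C$ contributes $(t-\ell)^+$.

*Checks:* Let $C$ be a set of $i\le k$ nodes. Let $\mathbf W_x$, $x\in C$, be blocks of length $N$ that are *mutually independent*. A *check* of length $N$ on $C$ is any random variable $G$ jointly distributed with $\mathbf W_C$. Its *cost* and *yield* are

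$$c(G)=\frac1N I(\mathbf W_C;G),\qquad y(G)=\sum_{j\in C}y_j(G),$$

where, by independence of the blocks,

$$y_j(G)=\frac1N I(\mathbf W_j;G\mid\mathbf S_C^j)=\alpha-\frac1N H(\mathbf W_j\mid \mathbf S_C^j,G).$$

For an integer $\ell\ge1$, define

$$\Phi_i(\ell)=\sup_{N,\,G}\{y(G)-\ell\,c(G)\}.\tag{8}$$

As a guide, a linear parity check that serves in the repair of $t$ nodes has cost $1$ and yield $t$. Independent repetition of a check preserves its cost and yield, so finitely many checks may always be given a common length.

By symmetry, (7) and (8) do not depend on the choice of $C$ or $x$. Both are finite and nonnegative. Since $I(S_x^j;U)\le I(W_x;U)$ and $y_j(G)\le c(G)$, both vanish when $\ell\ge i$. Taking $U=W_x$ shows that $\Psi_i(0)=i\beta$.

## B. Properties of Exact-Repair Codes

The proofs of the following three properties are given in Appendix A.

*Property 1 (Single letters suffice):* Let $|C|=i$ and $x\notin C$. If $\mathbf W_x$ has length $N$ and $V$ is any random variable, then

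$$\sum_{j\in C}I(\mathbf S_x^j;V)-\ell\,I(\mathbf W_x;V)\le N\,\Psi_i(\ell).$$

*Property 2 (Overlap produces checks):* For $1\le i\le k$ and $\ell\ge1$,

$$\Phi_i(\ell)\ge m\,\Psi_i(\ell)+i\,\delta-\ell\,\Delta .$$

*Property 3 (Removal of a node):* For $1\le i<k$ and $\ell\ge1$,

$$\Phi_{i+1}(\ell)\le\Phi_i(\ell)+\Psi_i(\ell-1)-\Psi_i(\ell).$$

Reconstruction and repair enter the converse only through Property 2.

## C. Staggered Checks

We now show that efficient checks force overlap. The construction uses $L$ layers of checks, in which layer $a$ reads node $x$ with a delay of $ax$.

The linear case motivates this choice. There, a dependence among the layers corresponds to a vector polynomial of degree less than $L$. If the dependence involves only repair checks of node $j$, the polynomial vanishes at a point determined by $j$. Hence one dependence can affect at most $L-1$ nodes. The next lemma takes the place of this count of roots for arbitrary random variables.

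Consider jointly distributed variables $g(a,u)$, with $a\in[L]$ and $u\in[T]$. For integers $j$ and $t$, the *star* $(j,t)$ consists of the variables with $u+aj=t$. It contains at most one variable from each layer $a$. Let $P_{j,t}$ be the collection of variables with $u+aj<t$.

Given $e\in[L-1]$, call $g(a,u)$ *low* if $a\le e$ and *high* otherwise. Let $X^e$ and $Y^e$ be the collections of all low and all high variables. Let $X^e_{j,t}$ and $Y^e_{j,t}$ be the low and high members of the star $(j,t)$.

*Lemma 4:* For every $i\ge1$ and $e\in[L-1]$,

$$\sum_{j=1}^{i}\sum_t I\big(X^e_{j,t};Y^e_{j,t}\mid P_{j,t}\big)\le I(X^e;Y^e).\tag{9}$$

*Proof:* For a total order $\prec$ on the index pairs $(a,u)$, put

$$h(\prec)=\sum_{g\text{ low}}H(g\mid\text{all variables preceding }g).$$

By the chain rule, and because conditioning reduces entropy,

$$H(X^e\mid Y^e)\le h(\prec)\le H(X^e).\tag{10}$$

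Write $\prec\ \sqsubseteq\ \prec'$ if, whenever a low variable precedes a high variable in $\prec$, it also does so in $\prec'$. We claim that this implies $h(\prec)\le h(\prec')$.

To see this, pass from $\prec$ to $\prec'$ by adjacent transpositions, each of which puts a pair into its $\prec'$-order. Exchanging two high variables changes no term of $h$. Exchanging two low variables preserves the sum of their two terms, by the chain rule. Any other exchange moves a low variable ahead of a high one. This removes one conditioning variable from one term, and so cannot decrease $h$. The claim follows.

For each $j$, sort the variables by increasing $u+aj$. Let $\prec_j^-$ break ties by decreasing $a$, and let $\prec_j^+$ break ties by increasing $a$. These orders differ only within stars, so

$$h(\prec_j^+)-h(\prec_j^-)=\sum_t\Big[H(X^e_{j,t}\mid P_{j,t})-H(X^e_{j,t}\mid Y^e_{j,t},P_{j,t})\Big]=\sum_t I\big(X^e_{j,t};Y^e_{j,t}\mid P_{j,t}\big).\tag{11}$$

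Suppose that a low variable $g(a,u)$ precedes a high variable $g(a',u')$ in $\prec_j^+$. Then $u+aj\le u'+a'j$ and $a<a'$, so $u+a(j+1)<u'+a'(j+1)$. Thus $\prec_j^+\ \sqsubseteq\ \prec_{j+1}^-$, and the claim gives $h(\prec_j^+)\le h(\prec_{j+1}^-)$.

The sum of (11) over $j\in[i]$ is therefore at most $h(\prec_i^+)-h(\prec_1^-)$. By (10), this is at most $I(X^e;Y^e)$. ∎

*Theorem 5 (Checks produce overlap):* For $1\le i\le k$ and $\ell\ge1$,

$$i\,\Psi_{i-1}(\ell-1)\ \ge\ (\ell+1)\,\Phi_i(\ell)+2\sum_{l>\ell}\Phi_i(l).\tag{12}$$

*Proof:* Take $C=[i]$ and $L=\ell+1+2i$. For $a\in[L]$, put

$$l_a=(\ell+i+1-a)^++(a-i-1)^+ .$$

This is the sequence $\ell+i,\dots,\ell+1,\ \ell,\dots,\ell,\ \ell+1,\dots,\ell+i$, in which $\ell$ occurs $\ell+1$ times. Since $\Phi_i(l)=0$ for $l\ge i$, the right side of (12) equals $\sum_a\Phi_i(l_a)$. It therefore suffices to show that any checks $G_1,\dots,G_L$ on $C$, of a common length $N$, satisfy

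$$i\,\Psi_{i-1}(\ell-1)\ge\sum_{a=1}^L\big(y(G_a)-l_a\,c(G_a)\big).\tag{13}$$

*The construction:* Fix a positive integer $T$. Let $\mathbf W_x(t)$, for $x\in C$ and $t\in[T+Li]$, be independent blocks of length $N$. In this proof, $\mathbf W_x$ stands for all the blocks of node $x$, and likewise for $\mathbf S_x^j$.

For $a\in[L]$ and $u\in[T]$, draw $g(a,u)$ from the conditional law of $G_a$, with the input

$$\big(\mathbf W_x(u+ax)\big)_{x\in C}.$$

All the draws are conditionally independent given $\mathbf W_C$. Note that the star $(j,t)$ consists exactly of the variables that read $\mathbf W_j(t)$. Let $\mathcal G$ be the collection of all the $g(a,u)$, and set

$$R_j=(\mathbf W_j,\mathbf S_C^j),\qquad J=I(\mathbf W_C;\mathcal G).$$

We bound $\sum_jI(R_j;\mathcal G)-\ell J$ from above and from below.

*Upper bound:* Put $V_x=(\mathcal G,\mathbf W_1,\dots,\mathbf W_{x-1})$. The nodes are independent, so $J=\sum_xI(\mathbf W_x;V_x)$. The tuple $R_j$ has one component for each node $x$, and that component is a function of $\mathbf W_x$. The chain rule therefore gives

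$$I(R_j;\mathcal G)\le I(\mathbf W_j;V_j)+\sum_{x\ne j}I(\mathbf S_x^j;V_x).$$

Summing over $j$ and applying Property 1 at each node, we obtain

$$\sum_jI(R_j;\mathcal G)-\ell J\le\sum_x\Big[\sum_{j\neq x}I(\mathbf S_x^j;V_x)-(\ell-1)I(\mathbf W_x;V_x)\Big]\le(T+Li)N\,i\,\Psi_{i-1}(\ell-1).\tag{14}$$

*Lower bound:* Fix $j$. Expand $I(R_j;\mathcal G)$ by the chain rule, taking the stars $(j,t)$ in order of increasing $t$ and the members of each star in order of increasing layer.

Let $g$ be the member of layer $a$ in the star $(j,t)$. Write $P=P_{j,t}$, and let $g_<$ be the members of this star in lower layers. The term contributed by $g$ is

$$I(R_j;g\mid g_<,P)=I(R_j,g_<;g\mid P)-I(g_<;g\mid P)\ge I(R_j;g\mid P)-I(g_<;g\mid P).\tag{15}$$

No variable in $P$ reads $\mathbf W_j(t)$, so this block is independent of $(\mathbf S_C^j,P)$. Hence

$$I(R_j;g\mid P)\ge I\big(\mathbf W_j(t);g\mid\mathbf S_C^j,P\big)=N\alpha-H\big(\mathbf W_j(t)\mid\mathbf S_C^j,P,g\big)\ge N\,y_j(G_a).\tag{16}$$

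The last step drops from the conditioning everything except $g$ and the repair data computed from the blocks that $g$ reads.

The subtracted term in (15) is zero if $a=1$. Otherwise it is at most $I(X_{j,t}^{a-1};Y_{j,t}^{a-1}\mid P)$, because $g_<=X_{j,t}^{a-1}$ and $g$ belongs to $Y_{j,t}^{a-1}$. Summing over all $g$ and all $j$, and applying Lemma 4 for each $e=a-1$, we get

$$\sum_jI(R_j;\mathcal G)\ge TN\sum_{a=1}^Ly(G_a)-\sum_{e=1}^{L-1}I(X^e;Y^e).\tag{17}$$

The collections $X^e$ and $Y^e$ are conditionally independent given $\mathbf W_C$, so

$$I(X^e;Y^e)=I(\mathbf W_C;X^e)+I(\mathbf W_C;Y^e)-J.$$

Since $L-1-\ell=2i$, inequality (17) becomes

$$\sum_jI(R_j;\mathcal G)-\ell J\ge TN\sum_ay(G_a)+2iJ-\sum_{e=1}^{L-1}\big[I(\mathbf W_C;X^e)+I(\mathbf W_C;Y^e)\big].\tag{18}$$

We bound $I(\mathbf W_C;X^e)$ by $J$ for the $i$ values $e>\ell+i$, and $I(\mathbf W_C;Y^e)$ by $J$ for the $i$ values $e\le i$. These terms cancel $2iJ$. For the remaining terms, conditional independence gives

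$$I(\mathbf W_C;X^e)\le TN\sum_{a\le e}c(G_a),\qquad I(\mathbf W_C;Y^e)\le TN\sum_{a>e}c(G_a).$$

Layer $a$ is counted $(\ell+i+1-a)^+$ times by the first bound and $(a-i-1)^+$ times by the second. This is $l_a$ times in all. Hence

$$\sum_jI(R_j;\mathcal G)-\ell J\ge TN\sum_a\big(y(G_a)-l_a\,c(G_a)\big).\tag{19}$$

Combining (14) with (19), dividing by $TN$ and letting $T\to\infty$ proves (13). ∎

## D. The Converse Inequality

We prove (5). Fix $s\in[k]$ and $Q=k-s$. The argument follows the diagonal $i=Q+\ell$, on which we write

$$\psi_\ell=\Psi_{Q+\ell}(\ell),\qquad \phi_\ell=\Phi_{Q+\ell}(\ell),\qquad \Theta_\ell=\sum_{l>\ell}\Phi_{Q+\ell}(l),\qquad E_\ell=(Q+\ell)\delta-\ell\Delta .$$

In particular, $\psi_0=Q\beta$. We have

$$\phi_\ell\ge m\psi_\ell+E_\ell\qquad(1\le\ell\le s),\tag{20}$$

$$(Q+\ell)\,\psi_{\ell-1}\ge(\ell+1)\phi_\ell+2\Theta_\ell\qquad(1\le\ell\le s),\tag{21}$$

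$$\psi_{\ell-1}+\Theta_{\ell-1}\ge\phi_\ell+\Theta_\ell\qquad(2\le\ell\le s).\tag{22}$$

Here (20) is Property 2 and (21) is Theorem 5. To obtain (22), sum Property 3 with $i=Q+\ell-1$ over the arguments $\ell,\ell+1,\dots$. The $\Psi$ terms telescope to $\psi_{\ell-1}$.

For $1\le\ell\le s+1$, define

$$\Lambda_\ell=(Q+\ell)\sigma_\ell\,\psi_{\ell-1}+\tau_\ell(\psi_{\ell-1}+\Theta_{\ell-1}).$$

As $\tau_1=0$, we have $\Lambda_1=Q(Q+1)\beta$. For $1\le\ell\le s$,

$$\Lambda_\ell\ \ge\ \gamma_\ell\phi_\ell+\tau_{\ell+1}\Theta_\ell\ \ge\ \gamma_\ell E_\ell+m\gamma_\ell\psi_\ell+\tau_{\ell+1}\Theta_\ell\ =\ \gamma_\ell E_\ell+\Lambda_{\ell+1}.\tag{23}$$

The first step uses (21), (22) and (4), the second uses (20), and the last uses (4) again. Summing (23) over $\ell$ and noting that $\Lambda_{s+1}\ge0$ gives (5).

## E. Equality at the Cascade Points

Let $\mu\in\{s-1,s\}$ with $\mu\ge1$. We exhibit numbers for which (20)–(22) hold with equality, $\psi_0=Q\beta_\mu$, and $\psi_s=\Theta_s=0$, where $\delta$ and $\Delta$ are those of mode $\mu$. The computation (23) then shows that (5) is an equality at $(\alpha_\mu,\beta_\mu,B_\mu)$.

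For $A\subseteq[k+1]$, put $\nu(A)=(m-1)^{\mu+1-|A|}$ if $1\le|A|\le\mu+1$, and $\nu(A)=0$ otherwise. By (2), for distinct $x$ and $j$,

$$\sum_{A\ni x}\nu(A)=\alpha_\mu,\qquad\sum_{A\ni x,\,j}\nu(A)=\beta_\mu.$$

For $|C|=i$ and $x\notin C$, set

$$\hat\Phi_i(l)=\sum_A\nu(A)\,(|A\cap C|-l)^+,\qquad \hat\Psi_i(l)=\sum_{A\ni x}\nu(A)\,(|A\cap C|-l)^+ .$$

We use these numbers in place of $\Phi$ and $\Psi$. Clearly $\hat\Psi_Q(0)=Q\beta_\mu$. Since $\mu\le s$, we also have $\hat\Psi_k(s)=0$, and $\hat\Phi_k(l)=0$ for $l>s$.

*Equality in (21):* By symmetry, $i\hat\Psi_{i-1}(\ell-1)=\sum_A\nu(A)\,t(t-\ell)^+$, where $t=|A\cap C|$. For every integer $t\ge0$,

$$t(t-\ell)^+=(\ell+1)(t-\ell)^++2\sum_{l>\ell}(t-l)^+ .$$

*Equality in (22):* Adding $x$ to $C$ raises $|A\cap C|$ by one exactly when $x\in A$. Hence $\hat\Phi_{i+1}(l)-\hat\Phi_i(l)=\hat\Psi_i(l-1)-\hat\Psi_i(l)$, and summing over $l$ gives the equality.

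*Equality in (20):* Take $x=k+1$ and $C\subseteq[k]$. For nonempty $A\subseteq[k]$, the quantity

$$\nu(A)+\nu(A\cup\{x\})-m\,\nu(A\cup\{x\})$$

equals $1$ if $|A|=\mu+1$, and $0$ otherwise. Summing it over the sets that contain a fixed $j\in[k]$ gives $\alpha_\mu-m\beta_\mu=\binom{k-1}\mu$, as stated in (3). Summing it with the weights $(|A\cap C|-\ell)^+$ gives

$$\hat\Phi_i(\ell)-m\hat\Psi_i(\ell)=\sum_{A\subseteq[k],\ |A|=\mu+1}(|A\cap C|-\ell)^+ .$$

When $i=Q+\ell$, each such $A$ has $|A\cap C|\ge\mu+1-(s-\ell)\ge\ell$. The positive part can therefore be dropped, and the sum equals

$$i\binom{k-1}\mu-\ell\binom k{\mu+1}=E_\ell.$$

This completes the proof of Theorem 2. ∎

*Remark 1 (Vanishing error):* Suppose that repair leaves a conditional entropy of at most $\varepsilon$, and that $H(W_K)\ge B-\varepsilon$. Only Property 2 is affected, and (5) holds with $\delta-\varepsilon$ and $\Delta+\varepsilon$ in place of $\delta$ and $\Delta$. Thus the region $\mathcal R$ is unchanged if errors with $\varepsilon=o(B)$ are permitted.

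# V. Conclusion

The storage-bandwidth tradeoff under exact repair has been determined for all $[n,k,d]$. Cascade codes attain it, so linear codes suffice and the number of nodes plays no role.

The converse converts overlap among the repair data of a node into efficient checks, and then converts the checks back into overlap. The second conversion, Theorem 5, uses nothing about the code beyond the joint law of one node and its outgoing repair data. It may therefore be of use in other models of repair.

# Appendix A
## Proofs of the Properties

*Proof of Property 1:* Write $W_{x,t}$ and $S^j_{x,t}$ for the $t$-th entries of the blocks, and put $U_t=(V,W_{x,1},\dots,W_{x,t-1})$. The entries are independent across $t$, so the chain rule gives

$$I(\mathbf W_x;V)=\sum_tI(W_{x,t};U_t),\qquad I(\mathbf S_x^j;V)\le\sum_tI(S_{x,t}^j;U_t).$$

Now apply (7) for each $t$. ∎

*Proof of Property 2:* We first show that any random variable $Z$ jointly distributed with the code satisfies, for $|C|=i$,

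$$\Phi_i(\ell)\ge\sum_{j\in C}\big(\alpha-H(W_j\mid S_C^j,Z)\big)-\ell\big(i\alpha-H(W_C\mid Z)\big).\tag{24}$$

The nodes of the code are dependent, so we must turn $Z$ into a check on independent blocks. This is done by matching types.

Let $(\mathbf W_C,\mathbf Z)$ consist of $N$ i.i.d. copies of $(W_C,Z)$. Independently of these, let $\tilde{\mathbf W}_x$, $x\in C$, be mutually independent blocks of length $N$. For each $x$ separately, choose $\pi_x$ uniformly among the permutations of $[N]$ that minimize the Hamming distance between $\mathbf W'_x=\tilde{\mathbf W}_x\circ\pi_x$ and $\mathbf W_x$.

The block $\tilde{\mathbf W}_x$ is exchangeable. Hence, for every value of $(\mathbf W_C,\mathbf Z)$, the permutations $\pi_x$ are independent and uniform. Thus $\pi=(\pi_x)_{x\in C}$ is independent of $(\mathbf W_C,\mathbf Z)$.

The minimal Hamming distance is half the $\ell_1$ distance between the two vectors of symbol counts. Its expectation is $o(N)$ by the law of large numbers. By Fano's inequality, $H(\mathbf W'_x\mid\mathbf W_x)$ and $H(\mathbf W_x\mid\mathbf W'_x)$ are $o(N)$, and the same holds for the corresponding blocks of repair data.

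Let $G=(\mathbf Z,\pi)$, regarded as a check on the blocks $\tilde{\mathbf W}_x$. Given $\pi$, the blocks $\tilde{\mathbf W}_x$ and $\mathbf W'_x$ determine each other, as do their repair data. Therefore

$$H(\tilde{\mathbf W}_C\mid G)\ge H(\mathbf W_C\mid\mathbf Z,\pi)-o(N)=N\,H(W_C\mid Z)-o(N),$$

$$H(\tilde{\mathbf W}_j\mid\tilde{\mathbf S}_C^j,G)\le N\,H(W_j\mid S_C^j,Z)+o(N).$$

Substituting into (8) and letting $N\to\infty$ gives (24).

Now choose a set $K\supseteq C$ of $k$ nodes, and let $K^c$ be the set of the other $m$ nodes. For each $x\in K^c$, generate a variable $U_x$ from $W_x$ through an arbitrary channel, with independent randomness for each $x$. Take

$$Z=\big(W_{K\setminus C},\,U_{K^c}\big).$$

Since $I(W_K;U_{K^c})\le\sum_{x\in K^c}I(W_x;U_x)$, reconstruction gives

$$H(W_C\mid Z)=H(W_K\mid U_{K^c})-H(W_{K\setminus C}\mid U_{K^c})\ge B-\sum_{x\in K^c}I(W_x;U_x)-(k-i)\alpha .\tag{25}$$

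For $j\in C$, the pair $(S_C^j,Z)$ determines the repair data sent to $j$ by all the other nodes of $K$. Exact repair therefore gives

$$H(W_j\mid S_C^j,Z)\le\sum_{x\in K^c}H(S_x^j\mid U_x)=m\beta-\sum_{x\in K^c}I(S_x^j;U_x).\tag{26}$$

Substituting (25) and (26) into (24), we obtain

$$\Phi_i(\ell)\ge i\delta-\ell\Delta+\sum_{x\in K^c}\Big[\sum_{j\in C}I(S_x^j;U_x)-\ell\,I(W_x;U_x)\Big].$$

Taking the supremum over each $U_x$ completes the proof. ∎

*Proof of Property 3:* Let $|C|=i$ and $x\notin C$, and let $G$ be a check of length $N$ on $C\cup\{x\}$. Let $U$ be any variable allowed in (7). Generate $\mathbf U$ by passing the entries of $\mathbf W_x$ through the channel of $U$, using fresh randomness. Regard $G'=(G,\mathbf U)$ as a check on $C$, and put $V=(G,\mathbf U,\mathbf W_C)$.

The block $\mathbf W_x$ is independent of $\mathbf W_C$, and $G$ and $\mathbf U$ are conditionally independent given all the blocks. Hence

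$$N\,c(G')=I(\mathbf W_C,\mathbf W_x;G,\mathbf U)-I(\mathbf W_x;V)\le N\,c(G)+I(\mathbf W_x;\mathbf U)-I(\mathbf W_x;V).\tag{27}$$

For $j\in C$,

$$\begin{aligned}
N\,y_j(G)&\le N\alpha-H(\mathbf W_j\mid\mathbf S_C^j,\mathbf S_x^j,G')\\
&=N\,y_j(G')+I(\mathbf W_j;\mathbf S_x^j\mid\mathbf S_C^j,G')\\
&\le N\,y_j(G')+H(\mathbf S_x^j\mid\mathbf U)-H(\mathbf S_x^j\mid V)\\
&=N\,y_j(G')+I(\mathbf S_x^j;V)-I(\mathbf S_x^j;\mathbf U).
\end{aligned}\tag{28}$$

The third line holds because $G'$ contains $\mathbf U$, while $V$ determines $(\mathbf W_j,\mathbf S_C^j,G')$. In addition, $V$ determines $G$ and all the repair data sent to $x$ from $C$, so

$$N\,y_x(G)\le I(\mathbf W_x;V).\tag{29}$$

Combining (27)–(29) gives

$$\begin{aligned}
y(G)-\ell\,c(G)\le{}& y(G')-\ell\,c(G')+\frac1N\Big[\sum_{j\in C}I(\mathbf S_x^j;V)-(\ell-1)I(\mathbf W_x;V)\Big]\\
&-\Big[\sum_{j\in C}I(S_x^j;U)-\ell\,I(W_x;U)\Big].
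\end{aligned}$$

Here $y(G')-\ell\,c(G')\le\Phi_i(\ell)$, and by Property 1 the first bracket is at most $N\Psi_i(\ell-1)$. Optimizing over $U$ and then over $G$ proves the property. ∎

# Appendix B
## Proof of Corollary 3

Put $b=k-1-p$, so that $1\le b\le k-1$. By (1), every code satisfies

$$B\le(k-b)\alpha+\Big(bm+\binom b2\Big)\beta,\qquad\text{that is,}\qquad b\,\delta-\Delta\le\binom b2\beta .\tag{30}$$

The given interior point satisfies (30) with equality, and the coefficients of $\alpha$ and $\beta$ in its first form are positive. By Theorem 1, the point lies in $\mathcal R$ if and only if it is a convex combination of normalized cascade points that satisfy (30) with equality.

*Case 1:* $b=1$.

By (3), mode $\mu$ has $\Delta-\delta=\binom{k-1}{\mu+1}$, which vanishes exactly when $\mu\in\{k-1,k\}$. Mode $k$ has $\delta=0$. Mode $k-1$ has $\delta=1$ and, by the binomial theorem, $\beta_{k-1}=1+m+\dots+m^{k-2}$.

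The segment joining these two modes thus consists of the points with $\delta=\Delta$ and $0\le\delta\le\beta/\beta_{k-1}$. Since $\delta=\beta-\theta$ when $p=k-2$, this is the stated condition.

*Case 2:* $b\ge2$.

We show that (30) is strict for every mode $\mu\ge2$. Only mode $1$ then remains, and it is the MBR point, which is not interior.

For $\mu=k$, strictness is clear because $\delta=\Delta=0$. For $2\le\mu\le k-1$, put $t=\mu+1\ge3$ and $v=k-\mu\ge1$. Equations (2) and (3) give

$$\delta=\frac tk\,\Delta,\qquad \beta_\mu\ge\binom{k-1}{\mu-1}=\frac{t(t-1)}{kv}\,\Delta .$$

It therefore suffices to prove that $2v(bt-k)<b(b-1)t(t-1)$.

Let $z=(b-1)t+1$. Then $bt-k=z-v$, so the left side is at most $z^2/2$. Finally, $z\le\frac43(b-1)t$ and $z<bt\le\frac32b(t-1)$. Multiplying these two bounds gives $z^2/2<b(b-1)t(t-1)$. ∎
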